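\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\theoremstyle{plain}
\newtheorem{THEOREM}{Theorem}
\newtheorem{LEMMA}[THEOREM]{Lemma}

\begin{document}

\begin{center}
\Large\textbf{The exact multifractal spectrum of the ground state
of a random Sutherland Lax matrix}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Random matrices whose entries decay like the inverse distance from the
diagonal are expected to have multifractal eigenvectors, but their
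multifractal spectra have been computed only perturbatively or numerically.
We determine such a spectrum exactly, for moments of every real order and at
every value of the model's parameter. The matrix is the Lax matrix of the
trigonometric Sutherland model, drawn from a Gibbs measure on the region where
it is positive definite, and the eigenvector is its ground state.
Action-angle duality turns the two-point moments of this vector into partition
functions of a gas of scattering data. We prove that the moments obey power
laws whose exponents are given by an integral equation of Bethe ansatz type.
The resulting spectrum is strictly concave and is not a parabola.
\end{abstract}

\section{Introduction}
The Lax matrices of the Calogero--Moser--Sutherland systems
\cite{Calogero,Sutherland,Moser} have a second life in the theory of
disordered media. Their off-diagonal entries decay like the inverse distance
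between the particles, and in one dimension this is the borderline between
localization and delocalization \cite{Levitov,MFDQS}. Bogomolny, Giraud and
Schmit \cite{BGS} therefore proposed random Lax matrices as models of the
Anderson transition, and obtained their eigenvalue distributions from
action-angle maps. The eigenvectors at such a critical point are believed to
be multifractal. For a unit eigenvector $\psi$ on $N$ sites, and two sites
$j,k$ at distance $r\gg1$, scaling theory (see e.g. \cite{EM}) predicts
\begin{equation}\label{scaling}
 \big\langle N|\psi_j|^{2(1-q)}|\psi_k|^{2q}\big\rangle
 \approx r^{-\Delta(q)-\Delta(1-q)} .
\end{equation}
The nonlinear function $\Delta$ is the multifractal spectrum, and it is
expected to satisfy $\Delta(q)=\Delta(1-q)$ \cite{MFME}. Computing it is a
central problem of the subject. The answer is a parabola when the wave function
is the exponential of a Gaussian free field \cite{LFSG}. For ensembles with
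inverse-distance hopping one has numerical results and expansions at the two
ends of the coupling range \cite{ME,BG1,BG2}. Recent rigorous work treats
localization lengths of power-law band matrices \cite{FYY} and multifractality
in models of another kind \cite{KU}. We know of no ensemble with
inverse-distance hopping for which the function $\Delta$ has been derived at
intermediate coupling, even heuristically. The purpose of this paper is to
compute it, with proof, for the ground state of one such ensemble.

Consider $N$ particles at distinct points $\theta_j$ of the circle, with
momenta $p_j\in\R$. The Hermitian matrix
\begin{equation}\label{H}
 H_{jj}=p_j,\qquad
 H_{jk}=\frac{\ri}{2\sin\frac{\theta_j-\theta_k}{2}}\quad(j\neq k)
\end{equation}
is the Lax matrix of the Sutherland Hamiltonian $\frac12\tr H^2$. Changing a
$\theta_j$ by $2\pi$ only conjugates it by a diagonal matrix of signs. For
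$\zeta,\beta>0$ we study the grand canonical probability measure proportional
to
\begin{equation}\label{Gibbs}
 \sum_{N\ge0}\frac{\zeta^N}{N!}\,\mathbf 1_{\{H>0\}}\,e^{-\beta\tr H}
 \prod_{j=1}^N\dd\theta_j\,\dd p_j .
\end{equation}
This is a Laguerre-type counterpart of the Gaussian weights in \cite{BGS}.
A similar positivity constraint defines the random Schr\"odinger operator of
\cite{STZ}. We keep $\zeta$ fixed and define $W>0$ by
\begin{equation}\label{W}
 We^W=2\pi\zeta .
\end{equation}
For orientation, the eigenvalues of $H$ are action variables and behave like
hard rods of unit length \cite{R3}. Hence $N$ has weights
$(2\pi\zeta/\beta)^Ne^{-\beta N(N-1)/2}/N!$, and $\beta N\to W$ as
$\beta\to0$. These facts are not used in the proofs.

Let $\psi$ be a unit eigenvector for the least eigenvalue of $H$. We write
$\langle\cdot\rangle$ for the expectation given that there are particles at
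two prescribed points $\theta_1<\theta_2<\theta_1+2\pi$. Explicitly,
$\langle O\rangle=I[O]/I[1]$, where $N=m+2$ and
\begin{equation}\label{Palm}
 I[O]=\sum_{m\ge0}\frac{\zeta^m}{m!}\int_{H>0}O\,e^{-\beta\tr H}\,
 \dd p_1\,\dd p_2\prod_{j=3}^{m+2}\dd\theta_j\,\dd p_j .
\end{equation}
Our objects of study are
\begin{equation}\label{Cq}
 C_q=\big\langle N|\psi_1|^{2(1-q)}|\psi_2|^{2q}\big\rangle\quad(q\in\R),
 \qquad r=\beta^{-1}\sin\tfrac{\theta_2-\theta_1}{2}.
\end{equation}
Up to a constant, $r$ is the chordal distance of the two sites in units of the
mean spacing.

The method comes from scattering theory. Ruijsenaars \cite{R1}, and for the
$BC_n$ root system Pusztai \cite{Pusztai}, analyzed the hyperbolic Sutherland
model by passing to the variables of its dual system. There the relevant
matrices are of Cauchy type, and their minors decompose into two-body phase
shifts
\begin{equation}\label{phi}
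 \varphi(u)=\ln(1+u^{-2}).
\end{equation}
We show that a hyperbolic Sutherland system is hidden in \eqref{Palm}. Its
space variable is the logarithm of the scale, and it occupies an interval of
length $2\ln r$. The effective hopping between the two marked sites is a
\emph{conserved quantity} of this system, so that $\Delta$ becomes a free
energy. The integration over angle variables that we use, and the resulting
type of integral equation, appear in Spohn's non-rigorous treatment of the
thermodynamics of the Calogero fluid \cite{Spohn}.

Section \ref{S2} collects the tools. In section \ref{S3} we express $C_q$ in
the dual variables (lemma \ref{L_exact}) and find the limit of the resulting
gas (lemma \ref{L_limit}). Theorem \ref{T_main} states that
$C_q=r^{-2\Delta(q)+o(1)}$ and gives the formula for $\Delta$, and theorem
\ref{T_shape} describes its shape. These results concern the edge of the
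spectrum, with $\Delta$ defined through \eqref{scaling}. What remains open is
discussed in section \ref{S4}.

\section{Preliminaries}\label{S2}
We need a maximum principle for the kernel $\varphi$, a change of coordinates
adapted to the marked sites, and two known duality maps. Below, $*$ denotes
convolution on $\R$, $x_+=\max(x,0)$, and $K_\nu$ is the modified Bessel
function of the second kind.

\subsection{Background material from potential theory}
Let $\cK$ be the space of real measurable $f$ with $|f|\le Ce^{q\varphi}$ for
some $C$ and some $q<\frac12$. Such an $f$ is the sum of a bounded function
and a compactly supported $L^p$ function with $p>1$. For $\operatorname{Im}z\ge0$
put
\[
 \cG f(z)=\int_\R\ln\left|\frac{z-u+\ri/2}{z-u-\ri/2}\right|^2f(u)\,\dd u .
\]
The kernel is twice the Green function of the half-plane. It is nonnegative
and has integral $4\pi\min(\operatorname{Im}z,\frac12)$. Thus $\cG f$ is
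bounded and continuous, and it vanishes on $\R$. On the line
$\operatorname{Im}z=\frac12$ it equals $\varphi*f$, and its Laplacian is the
measure $-4\pi f\,\dd u$ on that line. We shall use the Phragm\'en--Lindel\"of
principle in the following form: a bounded continuous function on the closed
half-plane that vanishes on $\R$, and is subharmonic where it is positive, is
nowhere positive.

\begin{LEMMA}\label{L_max}
(a) Let $f\in\cK$ and $\tau\ge0$. If $\varphi*f\le\tau\varphi$ at almost
every point where $f>0$, then $\varphi*f\le\tau\varphi$ everywhere.

(b) If $0\le h\in\cK$ and $R=1-\varphi*(hR_+)$, then $R\ge e^{-\varphi*h}$.

(c) For $q<\frac12$ the system
\begin{equation}\label{TBA}
 n=\zeta\exp(q\varphi-\varphi*n),\qquad R=1-\varphi*(nR)
\end{equation}
has at most one solution with $n\ge0$ and $R$ bounded. The first equation
alone determines $n$.
\end{LEMMA}

\begin{proof}
For (a), apply the principle to $(\cG f-\tau\cG\delta_0)_+$. At almost every
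point of the line where this function is positive we have $f\le0$.

Part (b) is an estimate of the type found in \cite{GH}. Consider
$v=e^{-\cG h}-1+\cG(hR_+)$, which equals $e^{-\varphi*h}-R$ on the line. The
inequality $\nabla^2e^{-g}\ge-e^{-g}\nabla^2g$ for smooth $g$ extends by
mollification to $g=\cG h$. So $\nabla^2v$ dominates the measure
$4\pi h(e^{-\varphi*h}-R_+)\dd u$ on the line, which is nonnegative where
$v>0$. Hence $v\le0$.

For (c), any solution $n\ge0$ lies in $\cK$. If $f$ is the difference of two
solutions, then $f>0$ implies $\varphi*f<0$, and likewise for $-f$. By (a),
$\varphi*f=0$, so the solutions coincide. The same reasoning applies to
$f=n(R-R')$.
\end{proof}

\subsection{From the circle to the line}
Let $H'$ be the submatrix of $H$ with indices $j\ge3$. Let $h_1,h_2$ be the
corresponding parts of the first two columns. If $H'>0$, its Schur complement
in $H$ is
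\begin{equation}\label{Schur}
 S=\begin{bmatrix}\varpi_1&\kappa\\ \bar\kappa&\varpi_2\end{bmatrix},\qquad
 \varpi_i=p_i-\Sigma_i,
\end{equation}
where $\Sigma_i=h_i^*H'^{-1}h_i$ and $\kappa=H_{12}-h_1^*H'^{-1}h_2$.

We send the marked sites to $0$ and $\infty$. Write
$\sigma=\sin\frac{\theta_2-\theta_1}2$ and $c=\cos\frac{\theta_2-\theta_1}2$.
For $j\ge3$ take $\theta_j\in(\theta_2-2\pi,\theta_2)$ and put
\[
 x_j=\frac{\sin\frac{\theta_j-\theta_1}2}{\sin\frac{\theta_2-\theta_j}2},\qquad
 d_j^2=\frac{\dd x_j}{\dd\theta_j}
 =\frac{\sigma}{2\sin^2\frac{\theta_2-\theta_j}2}
 =\frac{1+2cx_j+x_j^2}{2\sigma},\qquad \tilde p_j=\frac{p_j}{d_j^2},
\]
with $d_j>0$. Then $\dd\theta_j\dd p_j=\dd x_j\dd\tilde p_j$. Let
$X=\diag(x_j)$, $D=\diag(d_j)$ and $\one=(1,\dots,1)^T$. Let $A$ be the
rational Calogero--Moser Lax matrix, with $A_{jj}=\tilde p_j$ and
$A_{jk}=\ri/(x_j-x_k)$. The addition formula for the sine gives
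\[
 H'=DAD,\qquad h_1=\frac{\ri DX^{-1}\one}{\sqrt{2\sigma}},\qquad
 h_2=\frac{-\ri D\one}{\sqrt{2\sigma}},\qquad H_{12}=\frac{-\ri}{2\sigma}.
\]
In particular $H'>0$ is equivalent to $A>0$. In that case we define the
Hermitian matrix $Y=A^{1/2}XA^{1/2}$.

The commutation relation $XA-AX=\ri(\one\one^*-1)$ allows us to replace
$\one\one^*$ by $1-\ri[X,A]$ inside traces. The commutator drops out of both
$\Sigma_i$, and we obtain
\[
 2\sigma\Sigma_1=\tr(XAX)^{-1}=\tr(Y^{-2}A),\qquad 2\sigma\Sigma_2=\tr A^{-1}.
\]
Since $2\sigma\tr H'=\tr A+2c\tr Y+\tr(Y^2A^{-1})$, it follows that
\begin{equation}\label{energy}
 \beta(\tr H'+\Sigma_1+\Sigma_2)
 =\frac1{2r}\tr\Big((1+Y^{-2})A+(1+Y^2)A^{-1}+2cY\Big).
\end{equation}
The same relation, written as $AX+\ri\one\one^*=XA+\ri$, yields
\begin{equation}\label{kappa}
 2\ri\sigma\kappa=1+\ri\,\one^*(AX)^{-1}\one
 =\frac{\det(XA+\ri)}{\det(AX)}=\det(1+\ri Y^{-1}).
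\end{equation}

\subsection{Action-angle duality}\label{S_dual}
Let $\mathcal P=\{x_1>\dots>x_m\}\times\R^m$. We quote two results of
Ruijsenaars \cite{R1}. In each case the map is a diffeomorphism of
$\mathcal P$ that preserves the symplectic form up to sign, and hence
Lebesgue measure.

First, $A$ has simple eigenvalues $\alpha_1>\dots>\alpha_m$. In a suitable
orthonormal eigenbasis $X$ has diagonal entries $\chi_j$ and off-diagonal
entries $-\ri/(\alpha_j-\alpha_k)$. The first map is
$(x,\tilde p)\mapsto(\alpha,\chi)$.

On the region $A>0$ make the canonical substitution $s_j=\ln\alpha_j$,
$w_j=\alpha_j\chi_j$, whose image is $\mathcal P$. In the same basis we have
\[
 A=\diag(e^{s_j}),\qquad Y_{jj}=w_j,\qquad
 Y_{jk}=\frac{-\ri}{2\sinh\frac{s_j-s_k}2}\quad(j\ne k),
\]
so $Y$ is the Lax matrix of the hyperbolic Sutherland model. The second result
says that $Y$ has simple eigenvalues $u_1>\dots>u_m$, and that in its
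orthonormal eigenbasis $A$ becomes the Cauchy-type Lax matrix of the rational
Ruijsenaars--Schneider model. In particular
\begin{equation}\label{dual}
 (A^{\pm1})_{aa}=e^{\pm\xi_a}V_a,\qquad
 V_a=\exp\Big(\frac12\sum_{b\ne a}\varphi(u_a-u_b)\Big),
\end{equation}
with real $\xi_a$. The second map is $(s,w)\mapsto(u,\xi)$.

\section{The multifractal spectrum}\label{S3}
We first derive an exact formula for $C_q$, then study its asymptotics, and
finally read off the exponents.

\subsection{The moments in the dual variables}
Put $\ell=2\ln r$ and
\begin{equation}\label{k}
 k(t)=\int_\R\exp(-e^{-t/2}\cosh\xi)\,\dd\xi=2K_0(e^{-t/2}).
\end{equation}
For a finite set $\omega\subset\R\setminus\{0\}$ and a point
$u\notin\omega\cup\{0\}$ let
\[
 t(u)=t(u,\omega)=\ell-2\ln\big(|u|+|u|^{-1}\big)-\sum_{v\in\omega}\varphi(u-v),
\]
and for $v\in\omega$ write $t_v=t(v,\omega\setminus\{v\})$. On configurations
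$\omega=\{u_1,\dots,u_m\}$ we define
\begin{equation}\label{M}
\begin{gathered}
 \dd\cM=\sum_{m\ge0}\frac{\zeta^m}{m!}\prod_{v\in\omega}e^{-cv/r}k(t_v)\,
 \dd u_1\cdots\dd u_m,\\
 \Psi=\prod_{v\in\omega}e^{\varphi(v)},\qquad Z=\frac{\sqrt\Psi}r .
\end{gathered}
\end{equation}

\begin{LEMMA}\label{L_exact}
For every $q\in\R$,
\begin{equation}\label{exact}
 C_q=\frac{\int ZK_{1-2q}(Z)\,\dd\cM}{\int ZK_1(Z)\,\dd\cM}.
\end{equation}
In particular $C_q=C_{1-q}$. For $q<\frac12$ we also have
\begin{equation}\label{Green}
 \big\langle|\beta^{-1}(H^{-1})_{12}|^{2q}\big\rangle=\Gamma(1-2q)\,C_q .
\end{equation}
\end{LEMMA}

\begin{proof}
We have $\tr H=(\tr H'+\Sigma_1+\Sigma_2)+\varpi_1+\varpi_2$. By
\eqref{energy} and \eqref{dual}, $\beta$ times the bracket equals
\[
 \frac1{2r}\sum_a\Big(V_a(1+u_a^{-2})e^{\xi_a}+V_a(1+u_a^2)e^{-\xi_a}+2cu_a\Big).
\]
By \eqref{kappa}, $2\beta|\kappa|=Z$, which does not depend on $\xi$. The maps
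of section \ref{S_dual} preserve volume, and the integrals over the $\xi_a$
factorize into integrals \eqref{k}. Therefore, for any function of $|\kappa|$,
the sum over $m$ and the integral over $H'>0$ with the weight
$e^{-\beta(\tr H'+\Sigma_1+\Sigma_2)}$ amount to integration against $\cM$.
It remains to integrate over $\varpi_1,\varpi_2$, using
\begin{equation}\label{Bessel}
 \int_0^\infty\Big(\frac{|\kappa|}{\varpi}\Big)^{2q}
 e^{-\beta(\varpi+|\kappa|^2/\varpi)}\dd\varpi=\beta^{-1}ZK_{1-2q}(Z).
\end{equation}

Given $H'>0$, the condition $H>0$ means $\varpi_2>0$ and
$y:=\varpi_1-|\kappa|^2/\varpi_2>0$. Moreover
$|(H^{-1})_{12}|=|\kappa|/(y\varpi_2)$. Hence, for $q<\frac12$,
\begin{equation}\label{IG}
 I\big[|\beta^{-1}(H^{-1})_{12}|^{2q}\big]
 =\Gamma(1-2q)\,\beta^{-2}\int ZK_{1-2q}(Z)\,\dd\cM .
\end{equation}
The case $q=0$ gives $I[1]$.

We turn to the ground state. With $\Theta=\diag(\theta_j)$ and
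$f_j=e^{\ri\theta_j/2}$ we have $e^{\ri\Theta}He^{-\ri\Theta}=H+1-ff^*$. By
interlacing, the eigenvalues of $H$ are at least $1$ apart. So the least
eigenvalue $E$ is analytic in $p\in\R^N$. Its derivative
$\partial E/\partial p_1=|\psi_1|^2$ tends to $1$ as $p_1\to-\infty$, and is
therefore nonzero almost everywhere.

On the set where $\psi_1\ne0$ use the coordinates $E$ and $p_j^0=p_j-E$ for
$j\ge2$. Then $|\psi_1|^2\dd p=\dd E\,\dd p_2^0\cdots\dd p_N^0$. In the
notation \eqref{Schur}, now applied to the singular Lax matrix $H^0=H-E$,
these coordinates range over $E>0$, $(H^0)'>0$, $\varpi_2>0$, and
\[
 \varpi_1=|\kappa|^2/\varpi_2,\qquad |\psi_2/\psi_1|=|\kappa|/\varpi_2 .
\]
Since $\tr H=\tr H^0+NE$ and $N\int_0^\infty e^{-\beta NE}\dd E=\beta^{-1}$,
formula \eqref{Bessel} gives
\[
 I\big[N|\psi_1|^2|\psi_2/\psi_1|^{2q}\big]=\beta^{-2}\int ZK_{1-2q}(Z)\,\dd\cM .
\]
Together with \eqref{IG} and $K_\nu=K_{-\nu}$, this proves the lemma.
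\end{proof}

\subsection{Asymptotics of the dual gas}
For $q<\frac12$ let $\bP_q$ be the probability measure proportional to
$\Psi^q\dd\cM$, with expectation $\E_q$. It is well defined because $|c|<1$
and $e^{q\varphi}$ is locally integrable. The gas may contain a very large
number of particles, but only $O(\ell)$ of them lie in a bounded interval. We
therefore argue locally, by inserting one particle at a time.

\begin{LEMMA}\label{L_limit}
For every $q<\frac12$ the system \eqref{TBA} has a solution $(n_q,R_q)$ with
$\inf R_q>0$. As $r\to\infty$,
\begin{equation}\label{LLN}
 \E_q\big|\ell^{-1}\ln\Psi-1+R_q(0)\big|\to0
\end{equation}
uniformly in $c$. Moreover, for $r\ge2$ the quantity $\ell^{-1}\E_q\ln\Psi$ is
bounded, locally uniformly in $q$.
\end{LEMMA}

\begin{proof}
\emph{Step 1: a priori bounds.} With $x=e^{-t/2}$ we have $k'(t)=xK_1(x)$,
which increases from $0$ to $1$ as $t$ increases. Thus $k$ is increasing and
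convex, and $k(t)=t_++O(1)$. By \eqref{k} and Pr\'ekopa's theorem, $k$ is also
log-concave. Since $t(u)\le\ell$ and $e^{-t(u)/2}\ge|u|/r$, the asymptotics
$K_\nu(x)\sim\sqrt{\pi/2x}\,e^{-x}$ give, for $r\ge2$,
\begin{equation}\label{kbounds}
 e^{|u|/r}k(t(u))\le C\ell,\qquad e^{|u|/r}k'(t(u))\le C(1+|u|)^{1/2}.
\end{equation}

Put $g=\zeta e^{q\varphi}$. The ratio of the densities of $\bP_q$ at
$\omega\cup\{u\}$ and at $\omega$ is
\begin{equation}\label{lambda}
 \lambda(u)=g(u)\,e^{-cu/r}k(t(u))\,\Pi(u),\qquad
 \Pi(u)=\prod_{v\in\omega}\frac{k(t_v-\varphi(u-v))}{k(t_v)}\le1 .
\end{equation}
Relabelling the integration variables in \eqref{M} gives the insertion
identity (cf. \cite{NZ})
\begin{equation}\label{insert}
 \E_q\sum_{v\in\omega}G(v,\omega\setminus\{v\})
 =\int\E_q\big[\lambda(v)G(v,\omega)\big]\dd v\qquad(G\ge0).
\end{equation}
Let $\mu_r=\ell^{-1}\sum_{v\in\omega}\delta_v$. As $\lambda\le C\ell g$, we get
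\begin{equation}\label{apriori}
 \E_q\mu_r\le Cg\,\dd u .
\end{equation}
Two applications of \eqref{insert} show that the mass of any compact set under
$\mu_r$ has bounded second moment. Since
$\ell^{-1}\ln\Psi=\varphi*\mu_r(0)$, the last assertion of the lemma follows
from \eqref{apriori}.

\emph{Step 2: limit points.} Take any sequence $r\to\infty$, with arbitrary
values of $c$. By \eqref{apriori} the $\mu_r$ are tight in the vague topology.
Passing to a subsequence and using Skorokhod's representation, we may assume
that $\mu_r\to\mu$ almost surely. The random measure $\mu$ also satisfies
\eqref{apriori}.

Choose continuous compactly supported functions
$0\le\varphi_M\uparrow\varphi$. Since $g\in\cK$,
\[
 \varepsilon_M:=\sup_u\,(\varphi-\varphi_M)*g\,(u)\to0\qquad(M\to\infty).
\]
Together with \eqref{apriori} this shows that
$\varphi*\mu_r(u)\to\varphi*\mu(u)$ in mean, for every $u$. Set
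$R=1-\varphi*\mu$. Then $t(u)/\ell\to R(u)$ in probability for $u\ne0$.

Let $f\ge0$ be continuous with compact support. Let $F\ge0$ be a bounded
Lipschitz function of finitely many integrals of such functions against a
measure. Inserting one particle changes $F(\mu_r)$ by $O(1/\ell)$, so
\eqref{insert} implies
\begin{equation}\label{test}
 \E\Big[F(\mu)\int f\,\dd\mu\Big]
 =\lim\int f(u)\,\E\big[F(\mu_r)\,\lambda(u)/\ell\big]\dd u .
\end{equation}
Using $\Pi\le1$ and dominated convergence, we bound the right side by
$\E[F(\mu)\int fgR_+\dd u]$. As $F$ and $f$ are arbitrary, and $R$ is a
function of $\mu$, we conclude that almost surely $\mu=nR_+\dd u$ with
$0\le n\le g$. Lemma \ref{L_max}(b) now gives
\begin{equation}\label{positive}
 R\ge c_0:=\exp(-\sup\varphi*g)>0 .
\end{equation}
Consequently $k(t(u))/\ell\to R(u)$ and $k'(t(u))\to1$ in probability for
every $u\ne0$.

\emph{Step 3: the product $\Pi$.} Fix $u$, and put $\nu_v=k'(t_v)/k(t_v)$ and
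$y_v=\varphi(u-v)\nu_v$. By convexity and log-concavity of $k$, the factor of
$\Pi(u)$ indexed by $v$ lies between $(1-y_v)_+$ and $e^{-y_v}$. Hence
\begin{equation}\label{product}
 0\le\exp\Big(-\sum_vy_v\Big)-\Pi(u)\le\sum_vy_v\min(1,y_v).
\end{equation}
By \eqref{insert} the mean of the right side is at most
\[
 \int g(v)\varphi(u-v)\,\E\Big[e^{|v|/r}k'(t(v))
 \min\Big(1,\frac{\varphi(u-v)}{k(t(v))}\Big)\Big]\dd v .
\]
By \eqref{kbounds} the integrand is bounded by the integrable function
$Cg(v)\varphi(u-v)(1+|v|)^{1/2}$. By step 2 it tends to zero almost
everywhere. So the error in \eqref{product} tends to zero in mean.

To evaluate $\sum_vy_v$, put $R^M=1-\varphi_M*\mu\ge R$ and
$R_r^M=\max(c_0,1-\varphi_M*\mu_r)$. Almost surely $R_r^M\to R^M$ locally
uniformly, and inserting a particle changes $R_r^M$ by $O(1/\ell)$. Using
\eqref{insert} with the same dominating function, we find
\begin{align*}
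 &\limsup_{r\to\infty}\ \E\sum_v\varphi(u-v)\Big|\nu_v-\frac1{\ell R_r^M(v)}\Big|\\
 &\qquad\le\int g(v)\varphi(u-v)\,\E\Big|1-\frac{R(v)}{R^M(v)}\Big|\dd v
 \le C\varepsilon_M .
\end{align*}
On the other hand, vague convergence, \eqref{apriori} and $R_r^M\ge c_0$ show
that $\varphi*(\mu_r/R_r^M)(u)\to\varphi*(\mu/R^M)(u)$ in probability. As
$M\to\infty$ the last expression increases to $\varphi*n(u)$. Thus
$\sum_vy_v\to\varphi*n(u)$, and $\Pi(u)\to e^{-\varphi*n(u)}$, in probability.

\emph{Step 4: conclusion.} We have shown that
$\lambda(u)/\ell\to g(u)R(u)e^{-\varphi*n(u)}$ in probability for $u\neq0$.
Inserting this into \eqref{test}, we obtain $nR=gRe^{-\varphi*n}$ almost
surely. In view of \eqref{positive}, the pair $(n,R)$ solves \eqref{TBA}. By
lemma \ref{L_max}(c) it is deterministic and independent of the subsequence.
The convergence in mean of $\varphi*\mu_r(0)$ is then \eqref{LLN}.
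\end{proof}

\subsection{The exponents}
Since $\int\varphi=2\pi$, at $q=0$ the solution of \eqref{TBA} is constant:
$n_0=W/2\pi$ and $R_0=1/(1+W)$.

\begin{THEOREM}\label{T_main}
Fix $\zeta>0$. For $q<\frac12$ let $n_q$ be the unique nonnegative solution of
\begin{equation}\label{main_eq}
 n_q(u)=\zeta\Big(1+\frac1{u^2}\Big)^{q}
 \exp\Big(-\int_\R\ln\Big(1+\frac1{(u-v)^2}\Big)n_q(v)\,\dd v\Big).
\end{equation}
Then $n_q-W/2\pi$ is integrable, and the function
\begin{equation}\label{Delta}
 \Delta(q)=q-\int_\R\Big(n_q(u)-\frac W{2\pi}\Big)\dd u
\end{equation}
extends continuously to $\R$ by the rule $\Delta(q)=\Delta(1-q)$. For every
real $q$,
\begin{equation}\label{power}
 \big\langle N|\psi_1|^{2(1-q)}|\psi_2|^{2q}\big\rangle=r^{-2\Delta(q)+o(1)}
 \qquad(r\to\infty),
\end{equation}
uniformly in $\beta,\theta_1,\theta_2$. For $q<\frac12$ the moments
$\langle|\beta^{-1}(H^{-1})_{12}|^{2q}\rangle$ of the Green function obey the
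same power law.
\end{THEOREM}

\begin{proof}
For $q,q'<\frac12$ put $f=n_{q'}-n_q$ and
\[
 \eta=\ln(n_{q'}/n_q)=(q'-q)\varphi-\varphi*f .
\]
Suppose that $q'>q$. Where $f>0$ we have $\eta>0$, so lemma \ref{L_max}(a)
gives $\eta\ge0$ everywhere. Then $f\ge0$, and consequently
\begin{equation}\label{compare}
 0\le\ln(n_{q'}/n_q)\le(q'-q)\varphi\qquad(q<q'<\tfrac12).
\end{equation}
In particular $f$ is integrable, in either order of $q$ and $q'$. Multiply the
identity $1=R_q+\varphi*(n_qR_q)$ by $f=n_q(e^\eta-1)$ and integrate. Since
$\int\varphi\,n_qR_q=1-R_q(0)$, we obtain
\[
 \int f=(q'-q)(1-R_q(0))+\int n_qR_q(e^\eta-1-\eta),
\]
that is,
\begin{equation}\label{Taylor}
 \Delta(q')=\Delta(q)+(q'-q)R_q(0)-\int n_qR_q\,(e^\eta-1-\eta)\,\dd u .
\end{equation}
By \eqref{compare} the last integral is $O((q'-q)^2)$, locally uniformly.
Hence
\begin{equation}\label{derivative}
 \Delta'(q)=R_q(0)\in(0,1)\qquad(q<\tfrac12).
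\end{equation}
This gives the continuous extension.

Let $q<\frac12$. The logarithmic derivative of $\int\Psi^q\dd\cM$ in $q$ is
$\E_q\ln\Psi$. By lemma \ref{L_limit}, dominated convergence and
\eqref{derivative},
\[
 \frac1\ell\ln\frac{\int\Psi^q\dd\cM}{\int\dd\cM}
 \to\int_0^q(1-R_{q'}(0))\,\dd q'=q-\Delta(q).
\]
With $\nu=1-2q>0$, formula \eqref{exact} reads
\[
 C_q=r^{-2q}\;\frac{\int\Psi^q\dd\cM}{\int\dd\cM}\;
 \frac{\E_q[Z^\nu K_\nu(Z)]}{\E_0[ZK_1(Z)]}.
\]
The function $Z^\nu K_\nu(Z)$ is bounded and has a positive limit at $0$.
Under $\bP_q$ we have $2\ell^{-1}\ln Z\to-R_q(0)<0$, so $Z\to0$ in
probability. The same holds at $q=0$, and thus the last factor has a finite
positive limit. As $\ell=2\ln r$, this proves \eqref{power} for $q<\frac12$.

The case $q>\frac12$ follows from $C_q=C_{1-q}$. By H\"older's inequality
$\ln C_q$ is convex in $q$, so the convergence extends to $q=\frac12$. The
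last assertion follows from \eqref{Green}.
\end{proof}

\begin{THEOREM}\label{T_shape}
For every $\zeta>0$ the function $\Delta$ is strictly concave and
$1$-Lipschitz on $\R$. In particular, it is neither piecewise linear nor a
parabola. As $q\to0$,
\begin{equation}\label{expansion}
 \Delta(q)=\frac q{1+W}-\frac{Wq^2}{1+W}\int_0^\infty
 \Big(\frac{1-e^{-x}}{x+W(1-e^{-x})}\Big)^2\dd x+O(q^3).
\end{equation}
As $q\to-\infty$, the ratio $(\Delta(q)-q)/\sqrt{|q|}$ stays between two
positive constants. For fixed $q<\frac12$ and $W\to0$,
\begin{equation}\label{weak}
 \Delta(q)=q+\frac{W\,\Gamma(\frac12-q)}{\sqrt\pi\,\Gamma(-q)}+o(W).
\end{equation}
\end{THEOREM}

\begin{proof}
The integral in \eqref{Taylor} is positive for $q'\ne q$, because $\eta=0$
would force $f=0$ and then $(q'-q)\varphi=0$. So $\Delta$ is strictly concave
on $(-\infty,\frac12)$. With \eqref{derivative} and the symmetry, this gives
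the first assertion.

For the rest let $\eta=\ln(n_q/n_0)$. By \eqref{compare} it lies between $0$
and $q\varphi$. The equation $\eta=q\varphi-n_0\,\varphi*(e^\eta-1)$ therefore
gives $\eta+n_0\,\varphi*\eta=q\varphi+O(q^2)$ in $L^2$ as $q\to0$. The
Fourier transform $\hat\varphi(x)=2\pi(1-e^{-|x|})/|x|$ is positive, so
\[
 \hat\eta=\frac{q\hat\varphi}{1+n_0\hat\varphi}+O(q^2)\quad\text{in }L^2 .
\]
By \eqref{Taylor}, $\Delta(q)=qR_0-\frac12n_0R_0\|\eta\|_2^2+O(q^3)$, and
Plancherel's formula yields \eqref{expansion}.

For $q<0$ we have $n_0e^{q\varphi}\le n_q\le n_0\min(1,e^{W+q\varphi})$. The
lower bound gives $\int(n_0-n_q)\le4n_0\sqrt{|q|}$. The upper bound gives
$n_q\le n_0/2$ on an interval of length comparable to $\sqrt{|q|}$ when $|q|$
is large. This proves the assertion for $q\to-\infty$.

Finally, as $W\to0$ we have $\eta\to q\varphi$ pointwise, and
$|e^\eta-1|\le|e^{q\varphi}-1|$. Hence
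\[
 \frac{q-\Delta(q)}{n_0}\to\int_\R\big((1+u^{-2})^q-1\big)\dd u
 =-\frac{2\sqrt\pi\,\Gamma(\frac12-q)}{\Gamma(-q)},
\]
which is \eqref{weak}.
\end{proof}

\section{Discussion}\label{S4}
The solution rests on two algebraic facts. By \eqref{kappa}, the effective
hopping between the marked sites depends only on the action variables of a
hyperbolic Sutherland system. By \eqref{energy}, the Gibbs weight splits into
one factor for each conjugate angle. The phase shift $\varphi$ enters through
both facts, and this is why it serves in \eqref{main_eq} as the source and as
the kernel.

The ratio of gamma functions in \eqref{weak} is the one familiar from
first-order perturbation theory at strong multifractality \cite{ME,BG2}.
For the present ensemble, equation \eqref{main_eq} replaces that approximation
by a formula valid for all $W$. Since $\Delta$ is differentiable at $0$,
theorem \ref{T_main} and Markov's inequality also give the typical decay
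$|\beta^{-1}(H^{-1})_{12}|=r^{-1/(1+W)+o(1)}$ in probability. This exponent
interpolates between the decay of the bare hopping and no decay at all.

Three questions are not settled here. First, scaling theory predicts that the
mean of $\sum_j|\psi_j|^{2q}$ is $N^{1-q-\Delta(q)+o(1)}$, with the function
$\Delta$ found above. We have proved only the two-point law \eqref{power}.
Second, the insertion argument uses the grand canonical measure, and the
ensemble with fixed $N$ needs an additional argument. Third, at energies inside
the spectrum the matrix $A$ is indefinite. The hidden Sutherland system then
has two species of particles and bound states \cite{R2}, and the integral over
the angles no longer factorizes. We expect the bulk exponents to differ from
$\Delta$, and to be governed by the analogue of \eqref{TBA} for that system.

\end{document}
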